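\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Poincar\'e inequalities on p.c.f.\ sets]{Poincar\'e inequalities in the conformal gauge of post-critically finite self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which connected post-critically finite self-similar sets are quasisymmetric to a space with a doubling measure and a Poincar\'e inequality. We prove that these are exactly the sets with bounded turning and finitely many end points, and that the $(1,1)$-Poincar\'e inequality can then always be achieved. As a consequence, the Sierpi\'nski gasket of every dimension carries a diffusion with Gaussian heat kernel bounds for a metric in its conformal gauge.
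\end{abstract}

\maketitle

\section{Introduction}
This article is concerned with the existence of Poincar\'e inequalities on self-similar fractals, when the measure may be chosen freely and the metric may be changed quasisymmetrically. We settle this question for all connected post-critically finite (p.c.f.) self-similar sets.

A complete space with a doubling measure and a Poincar\'e inequality, called a PI space, supports a first order calculus and a theory of quasiconformal mappings, see \cite{HeiK98}, \cite{Che99} and \cite{HKST15}. The classical fractals are not PI spaces with their usual metrics and measures. It is much harder to decide whether another metric in the conformal gauge, together with another measure, can make them so. For related questions on the spaces that admit a PI structure we refer to \cite{KleS15}, \cite{DavE24} and \cite{EriM26}.

For p.c.f.\ sets the problem has been approached through diffusions. Building on work of Kusuoka \cite{Kus89}, Kigami \cite{Kig08} proved that a time change of Brownian motion on the planar Sierpi\'nski gasket has Gaussian heat kernel bounds in the harmonic geodesic metric. This gives a $(1,2)$-Poincar\'e inequality. Kajino and Murugan \cite[Problem~1.3]{KajM23} asked for which diffusions such bounds can be attained by a time change and a quasisymmetric change of metric. They proved that this is impossible for Brownian motion on the Vicsek set and on the $N$-dimensional gasket with $N\ge3$. In particular, the extension of Kigami's theorem stated in the earlier preprint \cite{CFKR17} cannot hold within the conformal gauge. Their theorem leaves open whether the obstruction lies in the set or in the chosen diffusion. To our knowledge it was not known whether the Sierpi\'nski tetrahedron is quasisymmetric to any PI space.

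Our main result, Theorem~\ref{main}, says that a connected p.c.f.\ set is quasisymmetric to a PI space if and only if it has bounded turning and only finitely many end points. In that case the strongest of the Poincar\'e inequalities, the one with $p=1$, can be achieved. No symmetry and no harmonic structure is assumed. Thus for the Vicsek set the obstruction lies in the set, while for the gaskets it disappears when the diffusion is changed. The case $p=1$ appears to be new even for the planar gasket.

The metric and the measure are built from a height function and a flow which runs upwards. This structure is familiar from the spaces of Laakso \cite{Laa00} and of Cheeger and Kleiner \cite{CheK15}, and the formula for the metric is as in \cite{CheK13}. Those spaces are designed to carry such a flow, whereas here the space is given. Changing the sizes of cells one generation at a time is a standard way to move within a conformal gauge, see \cite{TysW06} and \cite{Car13}. The difficulty is that the flow must not degenerate at any place or scale. We require that the net flux through every nonempty proper subset of the entrances of a piece is comparable to the total flux through that piece. We show that this condition can be passed to the next generation with the same constant. It then yields both the doubling property and the $(1,1)$-Poincar\'e inequality.

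Section~2 contains the definitions, and Section~3 shows that the two conditions are necessary. In Section~4 we cut the set into pieces and describe the graphs which they form. The flows are constructed in Section~5. In Section~6 we define the metric and the measure, prove the characterization and give examples. The argument uses finite ramification throughout, and it does not apply to sets such as the Sierpi\'nski carpet.

\section{Preliminaries}
We write $a\approx b$ if the ratio $a/b$ is bounded above and below by positive constants. An \emph{arc} is an injective path.

\begin{definition}
Let $(X,\varrho)$ be a complete metric space and $\mu$ a Borel measure with $0<\mu(2B)\le C\mu(B)<\infty$ for all balls $B$. Such a measure is called \emph{doubling}. A Borel function $g\ge0$ is an \emph{upper gradient} of $u$ if $|u(x)-u(y)|\le\int_\gamma g\,ds$ for every rectifiable path $\gamma$ from $x$ to $y$. Let $1\le p<\infty$. We call $(X,\varrho,\mu)$ a \emph{$p$-PI space} if there are constants $C$ and $\tau\geq 1$ such that
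\begin{equation}\label{PI}
\frac1{\mu(B)}\int_B|u-u_B|\,d\mu\le Cr\Big(\frac1{\mu(\tau B)}\int_{\tau B}g^p\,d\mu\Big)^{1/p}
\end{equation}
for all balls $B$ of radius $r$, all locally integrable $u$, and all upper gradients $g$ of $u$. Here $u_B$ is the mean of $u$ over $B$.
\end{definition}

Every $p$-PI space is quasiconvex, see \cite[Theorem~8.3.2]{HKST15}. We also need the following result, in which
\[\Lip u(x)=\limsup_{y\to x}\frac{|u(y)-u(x)|}{\varrho(x,y)}.\]

\begin{theorem}[{\cite[Theorem~2]{Kei03}}]\label{keith}
A complete metric space with a doubling measure is a $p$-PI space provided that \eqref{PI} holds for all Lipschitz functions $u$ with $g=\Lip u$.
\end{theorem}

\begin{definition}
A metric $\varrho$ belongs to the \emph{conformal gauge} of $(X,d)$ if there is a homeomorphism $\psi$ of $[0,\infty)$ such that $\varrho(x,y)/\varrho(x,z)\le\psi\big(d(x,y)/d(x,z)\big)$ whenever $x\ne z$. The space has \emph{bounded turning} if any two points $x,y$ lie in a continuum of diameter at most $Cd(x,y)$. A point is an \emph{end point} if it has arbitrarily small open neighbourhoods whose boundary is a single point.
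\end{definition}

Bounded turning, and the doubling property of a given measure, do not depend on the choice of metric within a conformal gauge.

\begin{definition}
Let $(K,d)$ be a compact connected metric space with more than one point. Let $F_i\colon K\to K$ be finitely many maps with $K=\bigcup_iF_i(K)$, and let $0<r_i<1$. For a word $w=i_1\dots i_m$ put $F_w=F_{i_1}\circ\dots\circ F_{i_m}$, $K_w=F_w(K)$ and $r_w=r_{i_1}\cdots r_{i_m}$. The sets $K_w$ are the \emph{cells}. We assume that there is $L$ with
\begin{equation}\label{sim}
L^{-1}r_w\,d(x,y)\le d(F_w(x),F_w(y))\le Lr_w\,d(x,y)
\end{equation}
for all $w$, $x$ and $y$. Every infinite word is then an \emph{address} of a point of $K$. Let $\mathcal C$ be the set of addresses of points in $\bigcup_{i\neq j}K_i\cap K_j$. We say that $K$ is a \emph{connected p.c.f.\ self-similar set} if deleting nonempty initial segments from the words of $\mathcal C$ gives only finitely many infinite words. The finite set of points with these addresses is denoted by $V_0$.
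\end{definition}

Condition \eqref{sim} holds with $L=1$ when the maps are similarities. By \cite[Section~1.3]{Kig01} we have
\begin{equation}\label{cells}
K_v\cap K_w\subset F_w(V_0)\quad\text{and}\quad V_0\cap K_w\subset F_w(V_0),
\end{equation}
where in the first inclusion neither word is an initial segment of the other. In particular $\partial K_w\subset F_w(V_0)$.

The cells of word length $m$ which contain a point $x$ form a connected neighbourhood of $x$. Hence $K$ is locally connected, and its connected open subsets are arcwise connected. There are at most $\#\mathcal C$ such cells. Indeed, if $x$ has several addresses and $w$ is their longest common initial segment, then all addresses of $F_w^{-1}(x)$ belong to the finite set $\mathcal C$.

Let $U$ be a connected open neighbourhood of $x$. Every component of $U\setminus\{x\}$ accumulates at $x$. For large $m$ it therefore meets $F_w(V_0)$ for one of the cells just mentioned. So there are at most $\#\mathcal C\cdot\#V_0$ components. Their number does not decrease as $U$ shrinks, and so for small $U$ they correspond to each other by inclusion. We call them the \emph{branches} at $x$. An arc from $x$ starts in a definite branch, and every branch contains the initial part of such an arc. If $S$ is a finite set, then each branch at a point of $S$ lies in one component of $K\setminus S$. It follows that there are finitely many components and that their closures are arcwise connected.

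The next lemma expresses our topological condition in the form in which it is used.

\begin{lemma}\label{ends}
The set $K$ has finitely many end points if and only if
\begin{equation}\tag{E}\label{E}
\text{for every $p\in K$, each component of $K\setminus\{p\}$ meets $V_0$.}
\end{equation}
\end{lemma}

\begin{proof}
Suppose that a component $U$ of $K\setminus\{p\}$ misses $V_0$. By \eqref{cells}, every set $F_v(U)$ is open and has boundary $\{F_v(p)\}$. Choose $w$ with $K_w\subset U$, and let $x$ be the fixed point of $F_w$. Then $F_v(x)\in F_vF_w^n(U)$ for all $n$, so the points $F_v(x)$ form a dense set of end points.

Conversely, an end point $x\notin V_0$ has an open neighbourhood which misses $V_0$ and has boundary $\{p\}$. This neighbourhood contains the component of $K\setminus\{p\}$ to which $x$ belongs, and so \eqref{E} fails.
\end{proof}

\emph{From now on $(K,d)$ is a connected p.c.f.\ self-similar set.}

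\section{End points and the failure of the Poincar\'e inequality}
We begin with the necessary conditions. The argument combines the porosity of the set available to arcs with the Lebesgue density theorem. Obstructions of this type are well known, compare \cite{MacTW13}.

\begin{theorem}\label{necessary}
Suppose that $(K,\varrho,\mu)$ is a $p$-PI space for some $p<\infty$ and some $\varrho$ in the conformal gauge. Then $K$ has bounded turning and finitely many end points.
\end{theorem}

\begin{proof}
Since $\varrho$ is quasiconvex, $(K,d)$ has bounded turning. Moreover, $\mu$ is doubling on $(K,d)$. Suppose that a component $U$ of $K\setminus\{a\}$ misses $V_0$, and fix $z\in U$. A continuum from $F_w(z)$ to the complement of $F_w(U)$ contains $F_w(a)$. By bounded turning and \eqref{sim}, the set $F_w(U)$ thus contains a $d$-ball of radius $cr_w$.

Let $Z_n$ be the union of the sets $F_w(U)$ over all words of length at least $n$. Every small $d$-ball of radius $r$ contains a cell $K_w$ with $r_w\approx r$. By doubling, $Z_n$ has positive lower density at every point, and so $\mu(K\setminus Z_n)=0$. Hence $Z=\bigcap_nZ_n$ has full measure.

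Each point of $Z$ is an end point, so it cannot be an interior point of an arc. The image of a nonconstant rectifiable path contains an arc, and therefore has positive length outside $Z$. Consequently $g=\infty\cdot\chi_{K\setminus Z}$ is an upper gradient of every function. As $g=0$ almost everywhere, \eqref{PI} shows that every continuous function on $K$ is constant, which is absurd. The claim follows from Lemma~\ref{ends}.
\end{proof}

\section{Junctions, pieces and their graphs}
In this section and the next we assume \eqref{E}. We cut $K$ along finite sets and record the result in graphs. The cells themselves are not quite suitable for this. Certain points with three or more branches have to be included among the cuts, and parts of $K$ which hang from a single piece have to be merged with it.

Let $V$ consist of $V_0$ and of all points $b$ for which at least three components of $K\setminus\{b\}$ meet $V_0$. Such a point has degree at least three in any finite tree in $K$ which contains $V_0$. Hence $V$ is finite.

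\begin{lemma}\label{three}
We have $V\cap K_w\subset F_w(V)$ for every word $w$. Every point with at least three branches lies in $F_w(V)$ for some $w$.
\end{lemma}

\begin{proof}
Let $b\in K_w\setminus F_w(V_0)$. Then $b\in F_w(V)$ as soon as three different components of $K_w\setminus\{b\}$ meet $F_w(V_0)$.

If $b\in V$, then $b\notin V_0$ by \eqref{cells}. Take arcs from $b$ to $V_0$ through three different components of $K\setminus\{b\}$. By \eqref{cells}, each of them reaches $F_w(V_0)$ without leaving $K_w$. This proves the first claim.

Now let $b$ have three branches and lie in no set $F_w(V_0)$. Take arcs from $b$ in three different components of $U\setminus\{b\}$, where $U$ is a small neighbourhood. Choose a cell $K_w\subset U$ which contains $b$ but none of the three arcs, and argue in the same way.
\end{proof}

Let $D_w$ be the set of points of $F_w(V)$ which lie in $V$ or have at least two branches. A point common to two cells of equal word length has at least two branches. Hence $\partial K_w\subset D_w$. By Lemma~\ref{three} we also have $V\cap K_w\subset D_w$ and $D_w\cap K_{wi}\subset D_{wi}$. It follows from \eqref{E} that
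\begin{equation}\label{Ew}
\text{for every $p\in K_w$, each component of $K_w\setminus\{p\}$ meets $D_w$.}
\end{equation}

For $s>0$ let $\mathcal W_s$ be the family of words $w$ with $r_w\le s$ which have no proper initial segment with this property, and put
\[V(s)=\bigcup_{w\in\mathcal W_s}D_w.\]
Thus $V(s)=V$ for $s\ge1$, and $V(s)$ increases as $s$ decreases. Every component of $K\setminus V(s)$ lies in a cell $K_w$ with $w\in\mathcal W_s$.

\begin{lemma}\label{reduced}
There are a constant $A\ge1$ and sets $S(s)$, $0<s\le1$, which increase as $s$ decreases, such that $V(As)\subset S(s)\subset V(s)$. Moreover, every point of $S(s)$ can be joined to $V$ by a path which avoids any prescribed component of $K\setminus S(s)$.
\end{lemma}

\begin{proof}
For a component $Q$ of $K\setminus V(s)$, let $Q^*$ be the set of points which cannot be joined to $V$ by a path avoiding $Q$. Then $Q^*$ is connected and contains $Q$. It is open, because its complement is a finite union of points and closures of components. A path to $V$ which avoids $Q$ also avoids $Q^*$. Put
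\[S(s)=V(s)\setminus\bigcup_QQ^*.\]
If $Q'\subset Q$ is a component for a smaller value of $s$, then $Q'^*\subset Q^*$. This gives the monotonicity.

Suppose that $x\in Q_1^*\cap Q_2^*$ with $Q_1\ne Q_2$, and take an arc from $x$ to $V$. Say that $Q_2$ is the last of the two components which it visits. Then the first one is $Q_1$, since otherwise $x$ could be joined to $V$ avoiding $Q_1$. As $x\in Q_2^*$, it follows that $Q_1\subset Q_2^*$, and hence $Q_1^*\subset Q_2^*$. So the maximal sets $Q^*$ are disjoint, and they are the components of $K\setminus S(s)$. This proves the last assertion.

It remains to find $A$. Let $y\in D_{wi}\setminus D_w$. Then $y$ is an interior point of $K_w$ with at least two branches. We claim that every sufficiently small connected set $Q\subset K_w\setminus\{y\}$ misses some arc in $K_w$ from $y$ to $D_w$. Otherwise a sequence of counterexamples shrinks to a point $z$. If $z\ne y$, then \eqref{Ew} gives an arc from $y$ to $D_w$ which avoids $z$, a contradiction. If $z=y$, we may assume that all the sets lie in one branch at $y$. Then \eqref{Ew} gives an arc from $y$ to $D_w$ which starts in another branch, again a contradiction.

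There are only finitely many pairs $(F_w^{-1}(D_w),F_w^{-1}(y))$. By \eqref{sim}, the claim therefore holds whenever $\diam Q\le\ep_0r_w$, with a fixed $\ep_0>0$. Now let $y\in D_v$ with $v\in\mathcal W_{As}$, and let $Q$ be a component of $K\setminus V(s)$. Every proper initial segment $w$ of $v$ has $r_w>As$, and $Q$ is either contained in $K_w$ or disjoint from it. If $A$ is large, the claim applies to each such $w$. Using it successively, we join $y$ to $V$ avoiding $Q$. Hence $y\in S(s)$.
\end{proof}

Let $0<\lambda<1$ be a small number, to be fixed in Lemma~\ref{graph}, and put $S_n=S(\lambda^n)$. Thus $S_0=V$. The points of the sets $S_n$ are called \emph{junctions}, and the components of $K\setminus S_n$ are the \emph{pieces of level $n$}. The pieces of level $n+1$ contained in a piece $P$ of level $n$ are its \emph{children}. By \eqref{E}, every piece has at least two boundary points.

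A piece $P$ of level $n$ lies in a cell $K_w$ with $w\in\mathcal W_{A\lambda^n}$, and $r_w\approx\lambda^n$. The set $F_w^{-1}(S_n\cap K_w)$ is contained in the union of the sets $F_u(V)$ with $r_u\ge A^{-1}\min_ir_i$. Hence the \emph{model} $F_w^{-1}(P)$ belongs to a finite family of sets which does not depend on $\lambda$. In particular,
\begin{equation}\label{size}
\diam P\le C\lambda^n,\qquad d(x,y)\ge c\lambda^n\quad\text{for distinct }x,y\in\partial P,
\end{equation}
with constants independent of $\lambda$.

Let $e_1,\dots,e_q$ be the branches at points of $\partial P$ which lie in $P$. We call them the \emph{entrances} of $P$. The point $p_i$ at which $e_i$ is a branch may be the same for several $i$. We regard the entrances as $q$ distinct ideal points attached to $P$. A point $b\in P$ is \emph{separating} if the entrances do not all lie in one component of $P\setminus\{b\}$. A \emph{node} of a tree is a point of degree at least three.

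\begin{lemma}\label{tree}
There is a finite tree $T_0$ whose leaves are $e_1,\dots,e_q$ and which otherwise lies in $P$, such that at each separating node the edges start in distinct branches.
\end{lemma}

\begin{proof}
Trees with the given leaves exist, since we can attach the entrances one at a time. Choose one which minimizes the sum of $\deg b-2$ over the separating nodes $b$.

Suppose that two edges at a separating node $b$ start in the same branch. Then in every neighbourhood of $b$ there is an arc which joins two different edges at $b$, avoids $b$, and meets $T_0$ only at its ends. Some pair of edges occurs for arbitrarily small neighbourhoods. Take such an arc $\gamma_1$ for this pair. Then take a second one, $\gamma_2$, whose ends $a,a'$ lie strictly between $b$ and the ends of $\gamma_1$. Replace the part of $T_0$ between $b$ and $a'$ by $\gamma_2$. The degree of $b$ drops by one, and the only new node is $a$. This node is not separating, because $(T_0\cup\gamma_1)\setminus\{a\}$ is connected. This contradicts minimality.
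\end{proof}

We associate with a piece $P$ of level $n$ a connected bipartite graph $H$, possibly with multiple edges. Its vertices are the children of $P$ and the junctions in $S_{n+1}\cap P$. Each branch at such a junction is an edge, which joins the junction to the child containing the branch. Let $Q_i$ be the child containing $e_i$, let $d_i$ be its degree in $H$, and let $N_i$ be the set of its neighbours. Let $H^\circ$ be the graph obtained by deleting $Q_1,\dots,Q_q$ from $H$.

A \emph{flow} $J$ on a graph is an antisymmetric function on the oriented edges. Its \emph{supply} at a vertex is the net outflow from that vertex. A \emph{load} on $P$ is a vector $j=(j_1,\dots,j_q)$ with sum zero, where $j_i$ is thought of as the flux into $P$ through $e_i$. We write $j(I)=\sum_{i\in I}j_i$. A load determines a function $\sigma$ on the vertices of $H^\circ$: each edge from $Q_i$ to a junction contributes $j_i/d_i$ to the value of $\sigma$ at that junction. We write $\sigma(Y)$ for the sum of $\sigma$ over $Y$.

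\begin{lemma}\label{graph}
If $\lambda$ is small enough, then there is $M\ge2$ such that the following hold for every piece $P$ and every load $j$ on $P$.
\begin{enumerate}[(i)]
\item The graph $H$ has at most $M$ vertices and at most $M$ edges. The children $Q_i$ are distinct, the sets $N_i$ are nonempty and disjoint, and $H^\circ$ is connected.
\item Let $v$ be a vertex of $H^\circ$, and let $Y$ be the union of some, but not all, of the components of $H^\circ-v$. Then $|\sigma(Y)|\ge M^{-1}\min_I|j(I)|$, where $I$ ranges over the nonempty proper subsets of $\{1,\dots,q\}$.
\item There is a flow $J^0$ on $H^\circ$ with supply $\sigma$ such that $|J^0(e)|\le M|\sigma(Y)|$ whenever $v$ and $Y$ are as in (ii), $v$ is a child, and $e$ is an edge at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
We identify $P$ with its model and measure distances there. The children then have diameter at most $C\lambda$. Since there are finitely many models, it suffices to treat one.

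Let $T_0$ be as in Lemma~\ref{tree}. Let $U_i(\ep)$ be the component of $P\cap B(p_i,\ep)$ which contains $e_i$. Fix $\ep$ so small that the sets $U_i(2\ep)$ are disjoint, that the closure of $U_i(2\ep)$ meets $\partial P$ only in $p_i$, and that $U_i(2\ep)$ contains no node and meets only the edge of $T_0$ ending at $e_i$. The set
\[Z_i=\partial U_i(\ep/2)\setminus\{p_i\}\]
is a compact subset of $U_i(\ep)$. Choose a connected open set $O_i\supset Z_i$ with compact closure in $U_i(\ep)$, and a point $z_i\in Z_i\cap T_0$. Let $T\subset P$ be the subtree spanned by $z_1,\dots,z_q$. For each node $b$ which is not separating, choose a finite tree $T_b\subset P\setminus\{b\}$ containing all the points $z_i$.

For small $\lambda$ the following statements hold.
\begin{enumerate}[(a)]
\item All children have diameter less than $\ep$. We have $Q_i\cup N_i\subset U_i(\ep/2)$, and $Q_i$ misses $T$ and all the sets $O_l$ and $T_b$.
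\item Every separating node is a junction of $H$.
\item A child which meets two edges of $T$ misses $T_b$ for some node $b$ which is not separating.
\end{enumerate}
For (b), note that a separating node has at least three branches, and apply Lemmas~\ref{three} and~\ref{reduced}. For (c), note that such a child lies close to a node. Close to a separating node it would lie in a single branch, by (b), and would meet only one edge. We fix $\lambda$ accordingly. The size of $H$ is then bounded by some $M$, and the assertions about $Q_i$ and $N_i$ follow from (a).

Let $x\in N_i$. By Lemma~\ref{reduced} there is an arc from $x$ to $V$ which avoids $Q_i$. It cannot leave $U_i(\ep/2)$ through $p_i$, since it would then pass through $e_i$ and meet $Q_i$. So it reaches $Z_i\subset O_i$. Hence $N_i\cup\{z_i\}$ lies in a path connected set $X_i\subset U_i(\ep)\setminus Q_i$.

An arc in $P$ gives a simple path in $H$ which uses only vertices met by the arc. Thus the sets $X_i$ and $T$ show that $N=\bigcup_iN_i$ lies in one component of $H^\circ$. Every component of $H^\circ$ meets $N$, because $H$ is connected. This proves (i).

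Next, every component of $H^\circ-v$ meets $N$. Otherwise all paths in $K$ from that component to $V$ would meet $v$. This contradicts \eqref{E} if $v$ is a junction, and Lemma~\ref{reduced} if $v$ is a child.

We define $J^0$ as follows. From each $x\in N_i$, send the amount $\sigma(x)$ to $z_i$ along an arc in $X_i$. Along each edge of $T$ send the amount $j(I)$ away from the leaves $z_i$, $i\in I$, which lie on one side of that edge. Replacing the arcs by simple paths in $H^\circ$, we obtain a flow with supply $\sigma$. Let $v$ and $Y$ be as in (ii).

Suppose first that $v$ meets some $U_i(\ep)$. Then $v\subset U_i(2\ep)$, so $v$ misses the sets $X_l$ with $l\ne i$ and the subtree spanned by the points $z_l$ with $l\ne i$. Hence all $N_l$ with $l\neq i$ lie in one component of $H^\circ-v$. So either $Y$ or its complement meets $N$ in a nonempty subset of $N_i$, and $|\sigma(Y)|\ge|j_i|/d_i$. If $v$ is a child, then $|J^0(e)|\le2|j_i|$ for every edge $e$ at $v$.

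Suppose now that $v$ meets no $U_i(\ep)$. Then each $N_i$ lies in one component of $H^\circ-v$, together with the vertex containing $z_i$. So $\sigma(Y)=j(I)$ for a nonempty proper set $I$. Since $v$ separates the points $z_i$, it meets $T$ and every $T_b$. If $v$ is a child, then by (c) it meets exactly one edge of $T$. The two sides of this edge determine $I$ up to complementation, and so $|J^0(e)|\le|j(I)|$ for every edge $e$ at $v$.

After doubling $M$ we have (ii) and (iii) in both cases.
\end{proof}

\section{Balanced flows}
We now pass a load from a piece to its children. It is essential that the constant in the following definition is not made worse in the process.

\begin{definition}
For a load $j$ put $\|j\|=\sum_i\max\{j_i,0\}$. The load is \emph{$\kappa$-balanced} if $|j(I)|\ge\|j\|/\kappa>0$ for every nonempty proper set $I$ of entrances.
\end{definition}

A flow is \emph{acyclic} if it is not strictly positive along any oriented cycle. The \emph{size} of a flow is the sum of its positive supplies. An acyclic flow decomposes into simple paths from vertices of positive supply to vertices of negative supply. Hence its inflow at any vertex is at most its size. A \emph{circulation} is a flow with zero supply.

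A \emph{block} of a connected graph is a maximal connected subgraph without a cut vertex, possibly a single edge. The blocks partition the edges, and every cycle lies in a block. Any two edges of a block lie on a common cycle. Two edges at a vertex $v$ lie in the same block exactly when they lead to the same component of the graph with $v$ deleted.

\begin{lemma}\label{perturb}
For every $\eta\in(0,1)$ there is $\delta=\delta(\eta)\in(0,\eta]$, depending also on $M$, with the following property. Let $J$ be an acyclic flow of size $m>0$ on a block with at most $M$ edges. Then there is a circulation $Z$ with $|Z|\le\eta m$ such that $J+Z$ is acyclic and $|J+Z|\ge2\delta m$ on every edge.
\end{lemma}

\begin{proof}
We may assume that $m=1$ and that the block has more than one edge. Let $\sigma$ be the supply of $J$. For positive conductances $c_e$, the electrical current with supply $\sigma$ is the flow with this supply which minimizes $\sum_eI(e)^2/c_e$. It is acyclic, and it is a rational function of the conductances. Suppose that a subgraph carries a flow with supply $\sigma$, and let the conductances outside it tend to zero. By the minimizing property, the current then tends to the current of the subgraph.

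Since $J$ is acyclic, there is a function on the vertices which increases strictly along $J$. So $J$ is the current for suitable conductances on its support. It is therefore a limit of currents for positive conductances on the whole block.

No edge $e$ has zero current for all conductances. Indeed, by the $st$-numbering theorem of \cite{LEC67} the vertices can be ordered, starting and finishing with the two ends of $e$, so that every proper initial segment and its complement are both connected. Since $\sigma\neq0$, some such segment $Y$ has $\sigma(Y)\ne0$. Form a spanning tree from $e$ and from spanning trees of $Y$ and of its complement. The flow on this tree with supply $\sigma$ has the value $\pm\sigma(Y)$ on $e$, and it is a limit of currents.

It follows that for generic conductances the current vanishes on no edge. Hence there is a circulation $Z$ with $|Z|\le\eta$ such that $J+Z$ is acyclic and nowhere zero. The same $Z$ works for all flows near $J$, since the signs of $J+Z$ do not change. The acyclic flows of size one form a compact set, and there are finitely many blocks with at most $M$ edges. This gives a uniform $\delta$.
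\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{refine}
There is $\kappa_0$ such that for each $\kappa\ge\kappa_0$ the following holds with a constant $C=C(\kappa)$. Let $j$ be a $\kappa$-balanced load on a piece $P$. Then there are $\kappa$-balanced loads $j^Q$ on the children of $P$ such that
\begin{enumerate}[(i)]
\item the load on $Q_i$ equals $j_i$ at $e_i$ and $-j_i/d_i$ at the other entrances;
\item at each junction of $H$ the values on the branches have sum zero, and the resulting flow on $H^\circ$ is acyclic;
\item $\|j\|/C\le|j^Q(e)|\le\|j\|$ for every entrance $e$ of every child $Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $c=(2M4^M)^{-1}$ and $\eta_*=c/(4M^2)$. Define, for $l=M,M-1,\dots,1$,
\[\eta_M=\eta_*,\qquad \delta_l=\delta(\eta_l),\qquad \eta_{l-1}=\eta_*\delta_l.\]
Then $\delta_1\le\delta_l\le\eta_l\le\eta_*$ for all $l\geq 1$, and
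\begin{equation}\label{hier}
\eta_l\le\eta_*\delta_k\quad\text{whenever }l<k.
\end{equation}
These numbers do not depend on $\kappa$. Let $\kappa_0=2(M^2+2M)/(c\delta_1)$.

The loads prescribed in (i) are $M$-balanced and satisfy (iii). It remains to construct a suitable acyclic flow $J$ on $H^\circ$ with supply $\sigma$. Take $J^0$ from Lemma~\ref{graph}. By subtracting flows along positive cycles we obtain an acyclic flow $J^1$ with the same supply and with $|J^1|\le|J^0|$.

Let $B_1,B_2,\dots$ be the blocks of $H^\circ$, and let $m_l$ be the size of the restriction of $J^1$ to $B_l$. We number the blocks so that $m_1\ge m_2\ge\dots$. The supply of this restriction consists of sums of $\sigma$ over disjoint sets, so $m_l\le\|j\|$, with equality if $B_l=H^\circ$. Otherwise $B_l$ contains a cut vertex $v$ of $H^\circ$. The supply of the restriction at $v$ is $-\sigma(Y)$, where $Y$ is the component of $H^\circ-v$ containing $B_l-v$. Thus $m_l\ge|\sigma(Y)|$, and Lemma~\ref{graph}(ii) gives
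\begin{equation}\label{ml}
\frac{\|j\|}{M\kappa}\le m_l\le\|j\|.
\end{equation}

Apply Lemma~\ref{perturb} on $B_l$ with $\eta=\eta_l$ to obtain a circulation $Z_l$. For each cycle $\gamma$ let $1_\gamma$ be a unit circulation along it, and let $t_\gamma\in[-1,1]$. Put
\[J=J^1+\sum_l\Big(Z_l+2^{-M}\delta_lm_l\sum_{\gamma\subset B_l}t_\gamma1_\gamma\Big).\]
There are at most $2^M$ cycles. So on $B_l$ the flow $J$ has the same signs as $J^1+Z_l$, and
\begin{equation}\label{J}
|J|\ge\delta_lm_l,\qquad |J-J^1|\le2\eta_lm_l.
\end{equation}
Hence $J$ is acyclic. It defines loads $j^Q$ on the children in $H^\circ$, and (ii) and (iii) hold.

Let $Q$ be a child in $H^\circ$, and let $I$ be a nonempty proper set of edges at $Q$. There are two possibilities. In the first, $I$ contains some but not all of the edges at $Q$ of a block $B_k$. Then a cycle $\gamma\subset B_k$ passes through $Q$ along one edge in $I$ and one edge outside $I$. So $j^Q(I)$ is an affine function of $t_\gamma$ with slope $\pm2^{-M}\delta_km_k$. If the $t_\gamma$ are independent and uniformly distributed, the inequality
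\begin{equation}\label{free}
|j^Q(I)|\ge c\delta_km_k
\end{equation}
fails with probability at most $c2^M$. There are at most $M2^M$ pairs $(Q,I)$. We may therefore fix the $t_\gamma$ so that \eqref{free} holds for all pairs of this kind, with one such $k$ for each pair. In the second possibility $Q$ is a cut vertex, and $j^Q(I)=\sigma(Y)$ for a set $Y$ as in Lemma~\ref{graph}(ii).

If $Q$ lies in only one block $B_k$, then $\|j^Q\|\le m_k$, and \eqref{free} shows that $j^Q$ is $\kappa_0$-balanced.

Let $Q$ be a cut vertex, and let $t$ be the least value of $|\sigma(Y)|$ over the sets $Y$ of Lemma~\ref{graph}(ii) with $v=Q$. Then $t\ge\|j\|/(M\kappa)$, and $t\le m_k$ for every block $B_k$ containing $Q$. By Lemma~\ref{graph}(iii) and \eqref{J}, there is a block $B_l$ containing $Q$ such that
\[\|j^Q\|\le M^2t+2M\eta_lm_l.\]
Put $a=|j^Q(I)|$. We know that $a\ge t$, or that $a\ge c\delta_km_k$ for a block $B_k$ containing $Q$. In both cases $t/a\le1/(c\delta_1)$. For the other term we have
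\[
\frac{\eta_lm_l}{a}\le
\begin{cases}
\eta_*M\kappa&\text{if }a\ge t,\\
\eta_*M\kappa/c&\text{if }a\ge c\delta_km_k\text{ and }l<k,\\
1/(c\delta_1)&\text{if }a\ge c\delta_km_k\text{ and }l\ge k.
\end{cases}
\]
The second line uses \eqref{hier} and \eqref{ml}, and the third uses $m_l\le m_k$. Consequently
\[\frac{\|j^Q\|}{a}\le\frac{M^2+2M}{c\delta_1}+\frac{2M^2\eta_*}{c}\,\kappa=\frac{\kappa_0}2+\frac\kappa2\le\kappa.\qedhere\]
\end{proof}

\section{The metric and the measure; the case $p=1$}
Until the statement of Theorem~\ref{main} we assume that $K$ has bounded turning and satisfies \eqref{E}. We assign a load $j^P$ to every piece, and a \emph{height} $h$ to every piece and every junction. They will be compatible in the following sense: the load is positive at an entrance of $P$ at the point $x$ if $h(x)<h(P)$, and negative if $h(x)>h(P)$. The \emph{length} of this entrance is $|h(x)-h(P)|>0$. Let $\ell(P)$ and $\ell'(P)$ be the largest and the smallest of these lengths, and put $\phi(P)=\|j^P\|$.

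Start with any injective function $h$ on $V$. For a piece $P$ of level zero choose $h(P)\notin h(V)$ between the least and the greatest value of $h$ on $\partial P$. Choose a compatible load in general position, so that none of its proper partial sums vanishes. Fix $\kappa\ge\kappa_0$ such that these finitely many loads are $\kappa$-balanced.

Suppose that $P$ has been treated. Its children receive the loads given by Theorem~\ref{refine}. Number the vertices of $H^\circ$ by distinct integers $\nu(v)\in\{1,\dots,M\}$ which increase along the acyclic flow, and put
\begin{equation}\label{height}
h(v)=h(P)+\frac{\ell'(P)}{8M}\,\nu(v),\qquad h(Q_i)=\frac{h(p_i)+h(P)}2.
\end{equation}
Let $\ell_i$ be the length of $e_i$ as an entrance of $P$. As an entrance of $Q_i$ it has length $\ell_i/2$. The other entrances of $Q_i$ have lengths between $3\ell_i/8$ and $5\ell_i/8$. The entrances of the remaining children have lengths between $\ell'(P)/(8M)$ and $\ell'(P)/8$. The new heights and loads are compatible, and so the induction continues.

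\begin{lemma}\label{compare}
The following hold with constants independent of the pieces.
\begin{enumerate}[(i)]
\item Every entrance $e$ of $P$ has length comparable to $\ell(P)$, and $|j^P(e)|\approx\phi(P)$.
\item If $Q$ is a child of $P$, then $c\ell(P)\le\ell(Q)\le\frac58\ell(P)$ and $\phi(Q)\approx\phi(P)$.
\item If $P$ and $P'$ have the same level and a common boundary point, then $\ell(P)\approx\ell(P')$ and $\phi(P)\approx\phi(P')$.
\item The heights of the junctions extend to a continuous function $h$ on $K$, and $\osc_{\overline P}h\le2\ell(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The preceding bounds give $\ell(Q)\le M\ell'(Q)$ for every child $Q$. Thus (i) and (ii) follow from these bounds and Theorem~\ref{refine}.

Consider the first level at which a point $x$ is a junction. At this level the branches at $x$ have comparable lengths and comparable fluxes. This follows from (i) and (ii) if the level is positive, and from finiteness if it is zero. At each later step the flux through a branch at $x$ is unchanged and its length is halved. Together with (i) this proves (iii).

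By \eqref{height} and induction, the heights of all junctions in $\overline P$ lie in the interval spanned by $h(\partial P)$. This interval has length at most $2\ell(P)$, which tends to zero uniformly with the level. The junctions are dense, and the closures of the pieces of a given level which contain $x$ form a neighbourhood of $x$. This gives (iv).
\end{proof}

We define
\[\varrho(x,y)=\inf\Big\{\osc_\gamma h:\ \gamma\text{ is a path from $x$ to $y$}\Big\}.\]
This function is symmetric and satisfies the triangle inequality.

For $x\in K$ choose nested pieces $P_n(x)$ of level $n$ whose closures contain $x$, and put $\ell_n(x)=\ell(P_n(x))$. Let $\Sigma_n(x)$ be the union of the closures of all pieces of level $n$ whose closures contain $x$. Let $\Omega_n(x)$ be the union of the closures of all pieces of level $n$ whose closures meet $\Sigma_n(x)$. It consists of a bounded number of pieces, on which $\ell$ is comparable and $\phi$ is comparable. We also put $\Omega_{-1}(x)=K$ and $\ell_{-1}(x)=1$. The sets $\Omega_n(x)$ decrease to $\{x\}$.

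\begin{lemma}\label{metric}
If $y\in\Omega_n(x)$, then $d(x,y)\le C\lambda^n$ and $\varrho(x,y)\le C\ell_n(x)$. If $y\notin\Omega_n(x)$, then $d(x,y)\ge c\lambda^n$ and $\varrho(x,y)\ge c\ell_n(x)$. Moreover, $\varrho$ is a metric in the conformal gauge of $(K,d)$.
\end{lemma}

\begin{proof}
The upper bounds follow from \eqref{size} and Lemma~\ref{compare}. Let $y\notin\Omega_n(x)$, and let $\gamma$ be an arc from $x$ to $y$. Its last point $a$ in $\Sigma_n(x)$ belongs to $S_n$. There $\gamma$ enters a piece $P\subset\Omega_n(x)$ of level $n$ through an entrance $e_i$, and later it leaves $P$ at another point of $\partial P$. By \eqref{size} we have $\diam\gamma\ge c\lambda^n$. In a locally connected space of bounded turning we can choose the arc with $\diam\gamma\le Cd(x,y)$. This gives the lower bound for $d$.

Any such arc passes through $Q_i$, and so it meets $N_i$. By \eqref{height}, the height of a point of $N_i$ differs from $h(a)$ by at least $7\ell_i/8$. Since every path from $x$ to $y$ contains an arc from $x$ to $y$, we obtain $\varrho(x,y)\ge c\ell_n(x)$.

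Thus if $n$ is the largest index with $y\in\Omega_n(x)$, then $d(x,y)\approx\lambda^n$ and $\varrho(x,y)\approx\ell_n(x)$. By Lemma~\ref{compare}(ii), the ratio $\ell_{n+k}(x)/\ell_n(x)$ lies between $c^k$ and $C(5/8)^k$ for $k\geq 0$. Hence $\varrho$ is a metric, and it is quasisymmetric to $d$ with a distortion function of the form $C\max\{t^\alpha,t^\beta\}$, where $\alpha,\beta>0$.
\end{proof}

Next we define the measure. For a piece $P$ with load $j$ put
\[m(P)=\sum_i|j_i|\,\ell_i=-\sum_ij_i\,h(p_i).\]
The two sums agree by compatibility. The first shows that $m(P)\approx\phi(P)\ell(P)$. The second, together with Theorem~\ref{refine}(i) and (ii), shows that $m(P)$ is the sum of $m(Q)$ over the children of $P$.

Place the mass $m(P)$ at a point of each piece $P$ of level $n$, and let $\mu$ be a weak limit of these measures as $n\to\infty$. The total mass of the pieces of level $n$ adjacent to a fixed junction tends to zero. Hence $\mu$ vanishes on the junctions, and
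\begin{equation}\label{mu}
\mu(P)=m(P)\approx\phi(P)\ell(P)
\end{equation}
for every piece $P$.

\begin{lemma}\label{poincare}
The space $(K,\varrho,\mu)$ is a $1$-PI space.
\end{lemma}

\begin{proof}
Let $B$ be a $\varrho$-ball with centre $x$ and radius $r$, and let $n$ be the largest index with $B\subset\Omega_n(x)$. By Lemma~\ref{metric},
\begin{equation}\label{ball}
\ell_n(x)\le Cr\quad\text{and}\quad B\subset\Omega_n(x)\subset CB.
\end{equation}
The same lemma gives $\Omega_{n+k}(x)\subset\frac12B$ for a fixed $k$. By \eqref{mu} and Lemma~\ref{compare}, the sets $\Omega_n(x)$ and $\Omega_{n+k}(x)$ have comparable measures. So $\mu$ is doubling.

Let $u$ be Lipschitz with respect to $\varrho$, and put $g=\Lip u$. Let $P$ be a piece with load $j$. The flux is conserved at the junctions inside $P$. Hence for every large $n$ the sum $\sum_ij_iu(p_i)$ equals the sum of the corresponding expressions for the pieces $Q\subset P$ of level $n$. Each load has sum zero, and so
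\[\Big|\sum_ij_iu(p_i)\Big|\le\sum_Q\phi(Q)\osc_{\overline Q}u\le C\int_P\frac{\osc_{\overline{P_n(x)}}u}{\ell_n(x)}\,d\mu(x).\]
The $\varrho$-diameter of $\overline{P_n(x)}$ is at most $2\ell_n(x)$. The integrand is therefore uniformly bounded, and its upper limit is at most $4g(x)$. Letting $n\to\infty$, we obtain
\begin{equation}\label{flux}
\Big|\sum_ij_iu(p_i)\Big|\le C\int_Pg\,d\mu.
\end{equation}

Let $a<b$ be consecutive values of $u$ on $\partial P$. Apply \eqref{flux} to the truncation $\min\{\max\{u,a\},b\}$. The left side becomes $(b-a)|j(I)|$, where $I=\{i:u(p_i)\ge b\}$ is nonempty and proper. Since $j$ is $\kappa$-balanced, we have $|j(I)|\ge\phi(P)/\kappa$. The number of points in $\partial P$ is bounded, so \eqref{mu} gives
\begin{equation}\label{bdry}
\osc_{\partial P}u\le C\,\frac{\ell(P)}{\mu(P)}\int_Pg\,d\mu.
\end{equation}

Let $u^P$ be the value of $u$ at a chosen point of $\partial P$. The graph $H$ is connected, and the children of $P$ have measure comparable to $\mu(P)$. Summing \eqref{bdry} over the children, we get
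\[|u^Q-u^P|\le C\,\frac{\ell(P)}{\mu(P)}\int_Pg\,d\mu\]
for every child $Q$ of $P$. If $P$ has level $n$ and $x\in P$ is not a junction, then $u^{P_k(x)}\to u(x)$. Telescoping and integrating, we find that
\[\int_P|u-u^P|\,d\mu\le C\sum_{k\ge n}\ \sum_{\substack{Q\subset P\\ Q\text{ of level }k}}\ell(Q)\int_Qg\,d\mu\le C\ell(P)\int_Pg\,d\mu.\]
The last step uses $\ell(Q)\le(5/8)^{k-n}\ell(P)$.

The set $\Omega_n(x)$ is made of a bounded number of comparable pieces, which are linked through common boundary points. The last estimate and \eqref{bdry} therefore give a number $u_0$ with
\[\int_{\Omega_n(x)}|u-u_0|\,d\mu\le C\ell_n(x)\int_{\Omega_n(x)}g\,d\mu.\]
By \eqref{ball} and doubling, this is \eqref{PI} with $p=1$ for the pair $(u,\Lip u)$. Theorem~\ref{keith} completes the proof.
\end{proof}

Combining Lemmas~\ref{ends}, \ref{metric} and~\ref{poincare} with Theorem~\ref{necessary}, we arrive at the characterization.

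\begin{theorem}\label{main}
For a connected p.c.f.\ self-similar set $(K,d)$ the following are equivalent.
\begin{enumerate}
\item $K$ has bounded turning and only finitely many end points.
\item There are a metric $\varrho$ in the conformal gauge and a measure $\mu$ such that $(K,\varrho,\mu)$ is a $1$-PI space.
\item There are a metric $\varrho$ in the conformal gauge and a measure $\mu$ such that $(K,\varrho,\mu)$ is a $p$-PI space for some $p<\infty$.
\end{enumerate}
\end{theorem}

The same conditions decide the existence of a diffusion with Gaussian behaviour. A heat kernel $p_t$ has \emph{two-sided Gaussian bounds} if, for all $t>0$ and almost all $x$ and $y$,
\[\frac{c_1\,e^{-C_1\varrho(x,y)^2/t}}{\mu(B(x,\sqrt t))}\le p_t(x,y)\le\frac{C_2\,e^{-c_2\varrho(x,y)^2/t}}{\mu(B(x,\sqrt t))}.\]

\begin{corollary}\label{gauss}
The conditions of Theorem~\ref{main} hold if and only if there are a metric $\varrho$ in the conformal gauge, a doubling measure $\mu$, and a strongly local regular Dirichlet form on $L^2(K,\mu)$ whose heat kernel has two-sided Gaussian bounds.
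\end{corollary}

\begin{proof}
A $1$-PI space is a $2$-PI space. On such a space Cheeger's differentiable structure \cite{Che99} gives a strongly local regular Dirichlet form whose energy density is comparable to the square of the minimal weak upper gradient. Its intrinsic metric is bi-Lipschitz equivalent to $\varrho$. By Sturm's theorem \cite{Stu96}, doubling and the Poincar\'e inequality then imply two-sided Gaussian bounds. Conversely, a complete space with a doubling measure and such a heat kernel is a PI space. This follows from \cite{KosZ12}; see \cite[Section~2.2]{EriM26}.
\end{proof}

We close with the two examples considered in \cite{KajM23}.

\begin{example}
Let $q_0,\dots,q_N$ be the vertices of a regular simplex, where $N\ge2$. The $N$-dimensional Sierpi\'nski gasket $K$ is generated by the maps $F_i(x)=(x+q_i)/2$. It is p.c.f.\ and quasiconvex in the Euclidean metric.

Let $\Gamma_n\subset K$ be the union of the edges of the simplices of generation $n$. The set $\Gamma_{n+1}$ consists of $N+1\ge3$ copies of $\Gamma_n$. Any two of these meet in one point, and these points are distinct. By induction, no $\Gamma_n$ has a cut point. If $x\ne p$, then for large $n$ a cell of generation $n$ joins $x$ to $\Gamma_n$ and avoids $p$. So $K\setminus\{p\}$ is connected, and \eqref{E} holds.

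Hence every Sierpi\'nski gasket is quasisymmetric to a $1$-PI space and carries a diffusion as in Corollary~\ref{gauss}. For $N\ge3$ this diffusion is not a time change of Brownian motion, by \cite{KajM23}.
\end{example}

\begin{example}
The Vicsek set is a dendrite with infinitely many end points. It is therefore not quasisymmetric to any PI space, and no diffusion on it has Gaussian bounds for a doubling measure and a metric in its conformal gauge. Cut points alone are not an obstruction, since the von Koch curve satisfies condition (1) of Theorem~\ref{main}.
\end{example}

\begin{thebibliography}{99}
\bibitem{Car13} M. Carrasco Piaggio, \emph{On the conformal gauge of a compact metric space}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{46} (2013), 495--548.
\bibitem{CFKR17} S. Chari, J. Frisch, D. J. Kelleher and L. G. Rogers, \emph{Measurable Riemannian structure on higher dimensional harmonic Sierpinski gaskets}, arXiv:1703.03380.
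\bibitem{Che99} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. \textbf{9} (1999), 428--517.
\bibitem{CheK13} J. Cheeger and B. Kleiner, \emph{Realization of metric spaces as inverse limits, and bilipschitz embedding in $L_1$}, Geom. Funct. Anal. \textbf{23} (2013), 96--133.
\bibitem{CheK15} J. Cheeger and B. Kleiner, \emph{Inverse limit spaces satisfying a Poincar\'e inequality}, Anal. Geom. Metr. Spaces \textbf{3} (2015), 15--39.
\bibitem{DavE24} G. C. David and S. Eriksson-Bique, \emph{Analytically one-dimensional planes and the combinatorial Loewner property}, arXiv:2408.17279.
\bibitem{EriM26} S. Eriksson-Bique and M. Murugan, \emph{Martingale and analytic dimensions}, arXiv:2609.38583.
\bibitem{HeiK98} J. Heinonen and P. Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. \textbf{181} (1998), 1--61.
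\bibitem{HKST15} J. Heinonen, P. Koskela, N. Shanmugalingam and J. T. Tyson, \emph{Sobolev spaces on metric measure spaces}, New Mathematical Monographs 27, Cambridge University Press, 2015.
\bibitem{KajM23} N. Kajino and M. Murugan, \emph{On the conformal walk dimension: quasisymmetric uniformization for symmetric diffusions}, Invent. Math. \textbf{231} (2023), 263--405.
\bibitem{Kei03} S. Keith, \emph{Modulus and the Poincar\'e inequality on metric measure spaces}, Math. Z. \textbf{245} (2003), 255--292.
\bibitem{Kig01} J. Kigami, \emph{Analysis on fractals}, Cambridge Tracts in Mathematics 143, Cambridge University Press, 2001.
\bibitem{Kig08} J. Kigami, \emph{Measurable Riemannian geometry on the Sierpinski gasket: the Kusuoka measure and the Gaussian heat kernel estimate}, Math. Ann. \textbf{340} (2008), 781--804.
\bibitem{KleS15} B. Kleiner and A. Schioppa, \emph{PI spaces with analytic dimension 1 and arbitrary topological dimension}, arXiv:1504.06646.
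\bibitem{KosZ12} P. Koskela and Y. Zhou, \emph{Geometry and analysis of Dirichlet forms}, Adv. Math. \textbf{231} (2012), 2755--2801.
\bibitem{Kus89} S. Kusuoka, \emph{Dirichlet forms on fractals and products of random matrices}, Publ. Res. Inst. Math. Sci. \textbf{25} (1989), 659--680.
\bibitem{Laa00} T. J. Laakso, \emph{Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e inequality}, Geom. Funct. Anal. \textbf{10} (2000), 111--123.
\bibitem{LEC67} A. Lempel, S. Even and I. Cederbaum, \emph{An algorithm for planarity testing of graphs}, Theory of Graphs (Rome, 1966), Gordon and Breach, New York, 1967, 215--232.
\bibitem{MacTW13} J. M. Mackay, J. T. Tyson and K. Wildrick, \emph{Modulus and Poincar\'e inequalities on non-self-similar Sierpi\'nski carpets}, Geom. Funct. Anal. \textbf{23} (2013), 985--1034.
\bibitem{Stu96} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces. III. The parabolic Harnack inequality}, J. Math. Pures Appl. (9) \textbf{75} (1996), 273--297.
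\bibitem{TysW06} J. T. Tyson and J.-M. Wu, \emph{Quasiconformal dimensions of self-similar fractals}, Rev. Mat. Iberoam. \textbf{22} (2006), 205--258.
\end{thebibliography}
\end{document}
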